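\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}
\newtheorem*{ThmD}{Theorem D}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\EQ}{\mathbb E_{\mathbb Q}}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\II}{\mathbb I}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Walsh--Fourier series beyond $L\log L$]{Almost Everywhere Convergence of Walsh--Fourier Series beyond $L\log L$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a weak type estimate for the maximal partial sum of a Walsh--Fourier series, of smaller order than the classical logarithmic one. It gives almost everywhere convergence in $L\log L\,(\log\log L)^{-\gamma}$ for $\gamma<1/24$. Thus $L\log L$ is a convergence class for the Walsh system, but not the largest one.
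\end{abstract}

\section{Introduction}

Let $\II=[0,1)$. For $n=\sum_{j\ge0}n_j2^j$ and $x=\sum_{j\ge0}x_j2^{-j-1}\in\II$ with binary digits $n_j,x_j$, the Walsh--Paley functions are $w_n(x)=(-1)^{\sum n_jx_j}$. For $f\in L_1(\II)$ put
\[
S_nf=\sum_{k<n}w_k\int_\II fw_k,\qquad S^*f=\sup_n|S_nf|.
\]
Logarithms are taken to base $2$, and $\varphi(L)$ is the class of functions with $\int\varphi(|f|)<\infty$.

The Fourier series of an integrable function may diverge almost everywhere. This is due to Kolmogorov for the trigonometric system and to Stein \cite{St} for the Walsh system. What survives in $L_1$ is strong summability, and even exponential summability, as shown by Rodin \cite{Ro} (see Schipp \cite{Sc} for Walsh series). Goginava, Gogoladze and Karagulyan \cite{GGK} proved a BMO estimate and exponential summability for quadratic partial sums of double Fourier series in $L\log L$. Behind these theorems stands an older question: for which functions is averaging needed at all? In other words, how large can a class $\varphi(L)$ of almost everywhere convergence be?

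Carleson \cite{Ca} and Hunt \cite{Hu} proved convergence in $L_p$, $p>1$. Billard \cite{Bi} and Sj\"olin \cite{Sj} did the same for the Walsh system, and Sj\"olin reached $L\log L\log\log L$. Extending the trigonometric theorem of Antonov \cite{An}, Sj\"olin and Soria \cite{SS} obtained the following.

\begin{ThmA}
If $f\in L\log L\log\log\log L$, then $S_nf\to f$ almost everywhere.
\end{ThmA}

In the opposite direction Bochkarev \cite{Bo} proved

\begin{ThmB}
If $\varphi(u)=u\psi(u)$, where $\psi$ is nondecreasing and $\psi(u)=o(\sqrt{\log u})$, then some $f\in\varphi(L)$ has an everywhere divergent Walsh--Fourier series.
\end{ThmB}

For trigonometric counterparts see Konyagin \cite{Ko} and Gabdullin \cite{Ga}. The conjecture that $L\log L$ suffices is discussed in \cite{Ko2}. Its trigonometric case is the subject of the recent preprint \cite{OA}, whose result is as follows.

\begin{ThmC}
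The trigonometric Fourier series of every $f\in L\log L$ converges to $f$ almost everywhere.
\end{ThmC}

None of these positive results goes beyond $L\log L$. Theorem A rests on the Hunt--Sj\"olin estimate, which says in essence that $|\{S^*f>CA\}|\le C\|f\|_1$ when $|f|\le2^A$. Our main result shows that the order $A$ is not sharp.

\begin{theorem}\label{T1}
There is an absolute constant $C$ such that, if $A\ge2$ and $|f|\le2^A$, then
\[
\Big|\Big\{x\in\II:\ S^*f(x)>\frac{CA}{(\log A)^{1/24}}\Big\}\Big|\le C\|f\|_1 .
\]
\end{theorem}

The gain is larger than the loss in the usual extrapolation. So we obtain a convergence class that strictly contains $L\log L$.

\begin{theorem}\label{T2}
Let $0<\gamma<1/24$. If
\[
\int_\II\frac{|f|\log(2+|f|)}{(\log\log(4+|f|))^{\gamma}}<\infty,
\]
then $S_nf\to f$ almost everywhere.
\end{theorem}

The classical condition $L\log^2L$ for integrability of $S^*f$ improves in the same way. This has a consequence for the rectangular sums $S_{n,m}f$ of double Walsh--Fourier series.

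\begin{theorem}\label{T3}
Let $\psi(u)=u\log^2(2+u)(\log\log(4+u))^{-1/24}$. Then
\[
\|S^*f\|_1\le C\Big(1+\int_\II\psi(|f|)\Big).
\]
If $\iint_{\II^2}\psi(|f|)<\infty$, then $S_{n,2^k}f\to f$ almost everywhere on $\II^2$ as $n,k\to\infty$.
\end{theorem}

As in \cite{Ro,GGK}, the John--Nirenberg inequality is a basic tool. It bounds $S_nf(x)$ by $\delta A$ plus the number of jumps larger than $\delta$ of the dyadic martingale of $fw_n$ at $x$. The relevant frequencies $n$ span a space of dimension about $A$ over $\mathbb F_2$, and a union bound over this space allows about $A$ jumps. The new point is Lemma \ref{Lmain}, which says that so many jumps are possible only on a small set. Its proof uses the polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and Tao \cite{GGMT}.

The argument depends on the linear structure of the dyadic group. It gives nothing new for the trigonometric system or for quadratic partial sums, and it does not determine the exact convergence class for the Walsh system.

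\section{Notations and lemmas}

We write $a\lesssim b$ if $a\le Cb$ with an absolute constant $C$. Shannon entropy is denoted by $H$ and relative entropy by $D(p\|q)$. Pinsker's inequality gives $\|p-q\|_1^2\le2D(p\|q)$. Hence, for a martingale $(p_j)$ of probability vectors,
\begin{equation}\label{pinsker}
\E\big(\|p_{j+1}-p_j\|_1^2\mid\F_j\big)\le2\big(H(p_j)-\E(H(p_{j+1})\mid\F_j)\big).
\end{equation}

All vector spaces are finite and over $\mathbb F_2$. For a real function $\mu$ on a space $X$, a set $Y\subset X$ and $a\in X^*$ we put
\[
\mu(Y)=\sum_{y\in Y}\mu(y),\qquad \widehat\mu(a)=\sum_{y\in X}\mu(y)(-1)^{a\cdot y}.
\]
The sum of $k$ independent copies of a random vector $Z$ is $Z^{(k)}$. Its entropy is nondecreasing in $k$. We use the following case of \cite[Theorem 1.8]{GGMT}.

\begin{ThmD}
Let $Z$ be a random vector and $\Delta=H(Z^{(2)})-H(Z)$. There is a subspace $V$ such that, for $U_V$ uniform on $V$ and independent of $Z$,
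\[
H(Z+U_V)-\tfrac12H(Z)-\tfrac12\dim V\le6\Delta .
\]
\end{ThmD}

Since $H(Z+U_V)=H(Z\bmod V)+\dim V\ge H(Z)$, it follows that
\begin{equation}\label{pfr}
H(Z\bmod V)\le12\Delta,\qquad\dim V\le H(Z)+12\Delta .
\end{equation}

The first three lemmas prove an \emph{approximate duality} statement. This notion, and the use of iterated sums to attack it, are due to Ben-Sasson and Ron-Zewi \cite{BZ}. Ben-Sasson, Lovett and Ron-Zewi \cite{BLZ} derived the exponent $O(N/\log N)$ from the Freiman--Ruzsa conjecture, whereas we need $N^{1-c}$. We borrow the descent through scales from the asymmetric Balog--Szemer\'edi--Gowers theorem \cite{TV}, the conditioning argument from \cite{RT}, and the idea of rank reduction from \cite{NW}.

\begin{lemma}\label{L1}
Let $Z$ take values in a space of dimension $n$, and let $H(Z^{(2^h)})\le0.6n$. Then there is a subspace $V$ with $\dim V\le0.9n$ and $H(Z\bmod V)\le5^{-\lfloor h/60\rfloor}n$.
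\end{lemma}

\begin{proof}
Put $e_i=0.6n\cdot5^{-i}$ and $V_0=\{0\}$. Suppose that $H(Z^{(2^{h-60i})}\bmod V_i)\le e_i$ and $60(i+1)\le h$. For some $t$ with $h-60(i+1)\le t<h-60i$, the entropy of $Z^{(2^t)}\bmod V_i$ grows by at most $e_i/60$ when $t$ is replaced by $t+1$. Apply \eqref{pfr} in the quotient by $V_i$. We get $V_{i+1}\supset V_i$ with
\[
\dim V_{i+1}\le\dim V_i+1.2e_i,\qquad H(Z^{(2^t)}\bmod V_{i+1})\le e_{i+1}.
\]
By monotonicity the induction continues up to $i=\lfloor h/60\rfloor$. Finally, $1.2\sum e_i=0.9n$.
\end{proof}

\begin{lemma}\label{L2}
Let $n$ be large, let $q$ be the largest power of $2$ not exceeding $n^{1/32}$, and let $k\in\{q^4,q^8\}$, $t=k^2q^{-3}$. Let $\alpha$ be a probability measure on a space of dimension $n$. Suppose that $\alpha^{*k}(\Sigma)\ge2^{-t}$ for a set $\Sigma$ with $\log|\Sigma|\le n/2+2t$. Then some affine subspace of dimension at most $0.9n$ has $\alpha$-measure at least $2^{-n^{1-c}}$, where $c>0$ is absolute.
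\end{lemma}

\begin{proof}
Let $(Z_1,\dots,Z_k)$ have the law $\alpha^{\otimes k}$ conditioned on $\sum Z_i\in\Sigma$. This law is exchangeable, and its relative entropy with respect to $\alpha^{\otimes k}$ is at most $t\le\sqrt n$. Let $\alpha_j$ be the conditional law of $Z_{j+1}$ given $Z_1,\dots,Z_j$, and put $d_j=\E D(\alpha_j\|\alpha)$. The numbers $d_j$ are nondecreasing and $\sum_{j<k}d_j\le t$. Hence $d_{k/2}\le2t/k$, and for some $j\le k/2-q$
\[
d_{j+q}-d_j\le4tq/k^2=4q^{-2}.
\]

Condition on $Z_1,\dots,Z_j$. By the chain rule, the law of $(Z_{j+1},\dots,Z_{j+q})$ has mean relative entropy $\sum_{i<q}(d_{j+i}-d_j)\le4/q$ with respect to $\alpha_j^{\otimes q}$. So the conditional law of $Y=Z_{j+1}+\dots+Z_{j+q}$ is at mean $\ell^1$-distance $O(q^{-1/2})$ from $\alpha_j^{*q}$. Their entropies therefore differ by $O(nq^{-1/2}+1)$ in the mean.

Given the other $k-q$ variables, $Y$ lies in a translate of $\Sigma$. The mutual information between $Y$ and those variables is at most $t$. Thus $H(Y)\le n/2+3t$, and for large $n$
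\[
\E\big[H(\alpha_j^{*q})+n^{1/4}D(\alpha_j\|\alpha)\big]\le0.6n .
\]
Fix a value of $\alpha_j$ for which the bracket is at most $0.6n$, and apply Lemma \ref{L1} to a vector $Z$ with this law. For the resulting $V$,
\[
\E\log\frac1{\alpha(Z+V)}\le H(Z\bmod V)+D(\alpha_j\|\alpha)\le n^{1-c}.\qedhere
\]
\end{proof}

The \emph{bias} of probability measures $\alpha$ on $X^*$ and $\beta$ on $X$ is the maximum of
\[
\sum_{a,y}g(a)g'(y)(-1)^{a\cdot y}\alpha(a)\beta(y)
\]
over real functions with $|g|,|g'|\le1$.

\begin{lemma}\label{L3}
There is $c_0>0$ such that the following holds for large $N$. If $\dim X\le N$ and $\alpha,\beta$ have bias at least $1/N$, then there are a subspace $V\subset X^*$, a coset of $V$ of $\alpha$-measure at least $2^{-N^{1-c_0}}$, and a coset of $V^\perp$ of $\beta$-measure at least $2^{-N^{1-c_0}}$.
\end{lemma}

\begin{proof}
Put $\operatorname{Sp}_\theta(\beta)=\{a:|\widehat\beta(a)|\ge\theta\}$. If $\alpha,\beta$ have bias at least $\theta$ and $k$ is even, then
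\begin{equation}\label{spec}
\alpha^{*k}\big(\operatorname{Sp}_{\theta^k/2}(\beta)\big)\ge\theta^k/2 .
\end{equation}
Indeed, $\sum_a\alpha^{*k}(a)|\widehat\beta(a)|\ge\sum_y\beta(y)\,\widehat{g\alpha}(y)^k\ge\theta^k$. The same holds with $\alpha$ and $\beta$ exchanged.

We describe one reduction step. Let $\dim X=n\ge\sqrt N$, and let the bias be at least $\delta\ge n^{-20}$, attained at $g,g'$. Let $\alpha_0$ be $\alpha$ conditioned on $\{|\widehat{g'\beta}|\ge\delta/2\}$. With $g_0=\operatorname{sgn}\widehat{g'\beta}$, let $\beta_0$ be $\beta$ conditioned on $\{|\widehat{g_0\alpha_0}|\ge\delta/4\}$. Both conditioning sets have measure at least $\delta/4$. Any conditioning of $\alpha_0$ has bias at least $\delta/2$ with $\beta$. Any conditioning of $\beta_0$ has bias at least $\delta/4$ with $\alpha_0$.

Take $q$ from Lemma \ref{L2} and put
\[
\delta_1=\tfrac12(\delta/4)^{q^4},\qquad\delta_2=\tfrac12\delta_1^{q^8},\qquad\Sigma=\operatorname{Sp}_{\delta_1}(\beta_0).
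\]
For large $n$ we have $\log(1/\delta_1)\le q^5$ and $\log(1/\delta_2)\le q^{13}$. If $|\Sigma|\le2^{n/2}$, then by \eqref{spec} Lemma \ref{L2} applies to $\alpha_0$ with $k=q^4$. Otherwise let $\pi$ be uniform on $\Sigma$. It has bias at least $\delta_1$ with $\beta_0$, and Parseval's identity gives $|\operatorname{Sp}_{\delta_2}(\pi)|\le\delta_2^{-2}2^{n/2}$. So by \eqref{spec} Lemma \ref{L2} applies to $\beta_0$ with $k=q^8$.

In either case, after conditioning on sets of measure at least $2^{-2n^{1-c}}$, the bias is at least $\delta/4$ and one of the two measures lives on an affine subspace of dimension at most $0.9n$. Say $\alpha$ lives on $a_0+V_0$. Translate $\alpha$ by $a_0$ and project $\beta$ to $V_0^*=X/V_0^\perp$. The bias is preserved, since we may replace $g'(y)(-1)^{a_0\cdot y}$ by its conditional expectation. A pair of cosets as in the lemma for the smaller problem lifts to such a pair for the original one. The other case is symmetric.

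After at most $4\log N$ steps the dimension is less than $\sqrt N$. Throughout, the bias stays above $N^{-9}\ge n^{-18}$. At the end take $V=\{0\}$ and the heaviest atom of $\alpha$. The total loss of measure is $2^{-O(N^{1-c}\log N+\sqrt N)}$.
\end{proof}

From now on $c_1=c_0/3$ and $\eta_0=N^{1-c_1}$.

\begin{lemma}\label{L4}
Let $N$ be large, $\dim X\le N$, $|\mu|\le\rho$ and $\rho(X)\le1$. Let $T\subset X$ be a subspace and $\eta>0$. There exist
\begin{itemize}
\item a set $G^+\subset\operatorname{supp}\rho$ covered by $2^{\eta+\eta_0}$ cosets of $T$,
\item a list of at most $N^2$ pairs $(S,\Gamma)$, where $S$ is a subspace with $\dim(S+T)>\dim T+\eta$, and $\Gamma\subset S^*$ has $|\Gamma|\le2^{\eta_0}$,
\end{itemize}
such that every $a\in X^*$ satisfies either $a|_S\in\Gamma$ for a listed pair, or
\[
|\widehat\mu(a)|\le\rho(G^+)+3/N .
\]
\end{lemma}

\begin{proof}
Put $\kappa=N^{1-c_0}$ and $\lambda=N^{-c_0/2}$. Start with $Y=\operatorname{supp}\rho$. While $\rho(Y)>1/N$, choose an affine subspace $y_0+S$ maximizing
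\[
\log\rho\big(Y\cap(y_0+S)\big)-\lambda\dim S ,
\]
and remove from $Y$ the \emph{class} $B=Y\cap(y_0+S)$. Comparison with $S=X$ gives $\rho(B)\ge2^{-\lambda N}/N$. So there are at most $2^{\eta_0}$ classes.

Call $B$ \emph{active} for $a$ if $|\widehat{\mu\one_B}(a)|\ge\rho(B)/N$. This depends only on $a|_S$. Let $\Gamma\subset S^*$ be the set of such restrictions. If $\Gamma\neq\emptyset$, apply Lemma \ref{L3} to the uniform measure on $\Gamma$ and to $\rho\one_B/\rho(B)$ translated by $y_0$. We get $V\subset S^*$ with $|V|\ge2^{-\kappa}|\Gamma|$, and an affine subspace of codimension $\dim V$ in $y_0+S$ that carries at least $2^{-\kappa}$ of the mass of $B$. Maximality gives $\lambda\dim V\le\kappa$. Hence $\log|\Gamma|\le\kappa+\kappa/\lambda\le\eta_0$.

Let $G^+$ be the union of the classes with $\dim(S+T)\le\dim T+\eta$, and call the other classes \emph{wide}. If $|\widehat\mu(a)|>\rho(G^+)+3/N$, then the wide classes active for $a$ have total mass more than $1/N$. Make $N^2$ independent draws, each yielding a wide class $B$ with probability $\rho(B)$, and nothing with the remaining probability. For a given such $a$, the probability that no active class is drawn is at most $e^{-N}$. As $|X^*|\le2^N$, some outcome serves all of them.
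\end{proof}

\begin{lemma}\label{L5}
Let $\dim X\le N$, $0<\eps<1$, $\eta\ge1$ and $12\eta\log(N+1)\le\eps s$. Let $T$ be a random subspace and $G$ a random set covered by $2^{2\eta}$ cosets of $T$. Let $B\subset X$ be a fixed set with $\PP(y\in G)\ge1-\eps$ for all $y\in B$. Then every subspace $R_0$ lies in a fixed subspace $R$ such that $B$ is covered by $2^s$ cosets of $R$ and
\begin{equation}\label{cheap}
\E\big[\dim(R+T)-\dim(R_0+T)\big]\le3\eps(\dim R-\dim R_0).
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $B$ meets more than $2^s$ cosets of $R_0$. It suffices to find $R\supsetneq R_0$ satisfying \eqref{cheap}, and then to iterate. Let $B_0\subset B$ contain one point from each of these cosets. For nonempty $B'\subset B_0$ let $d(B')$ be the dimension of the span of $B'-B'$ modulo $R_0$. Put $\theta=s/(2\log(N+1))$, and choose $B'$ maximizing
\[
\log|B'|-\theta\log(1+d(B')).
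\]
The maximum exceeds $s/2$, so $d=d(B')\ge1$. Let $R=R_0+\operatorname{span}(B'-B')$.

With probability at least $1-2\eps$, at least half of $B'$ lies in $G$. In that case a coset of $T$ contains a subset $B''\subset B'$ with $|B''|\ge2^{-3\eta}|B'|$. By maximality,
\[
\log\frac{1+d}{1+d(B'')}\le\frac{3\eta}\theta\le\frac\eps2 .
\]
Since $B''-B''\subset R\cap T$, we get
\[
\dim(R+T)-\dim(R_0+T)\le d-d(B'')\le\eps d .
\]
In the remaining case the left side is at most $d$.
\end{proof}

The next lemma is standard; for (i) see \cite{Gar}.

\begin{lemma}\label{L6}
Let $(\F_j)$ be a finite filtration on a finite probability space.

{\rm(i)} Let $\zeta_j$ be $\F_j$-measurable, $0\le\zeta_j\le K$, and $\E(\sum_{i>j}\zeta_i\mid\F_j)\le K$ for all $j\ge0$. Then $\E(2^{\sum_{j\ge1}\zeta_j/(4K)}\mid\F_0)\le2$.

{\rm(ii)} Let $\PP(E)\ge1/N$ and $\Q=\PP(\cdot\mid E)$. Let $U$ be a random variable on $E$, and let $\E2^{Z_u}\le2^K$ for each value $u$ of $U$. Then
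\[
\EQ Z_U\le K+H(U)+\log N,
\]
where the entropy is taken under $\Q$.
\end{lemma}

\begin{proof}
(i) We have $(\sum\zeta_j)^n\le n!\sum_{j_1\le\dots\le j_n}\zeta_{j_1}\cdots\zeta_{j_n}$. Successive conditioning bounds the conditional mean of the right side by $n!(2K)^n$. Now sum the exponential series.

(ii) Put $q(u)=\Q(U=u)$. By Jensen's inequality,
\[
\EQ\big(Z_U+\log q(U)\big)\le\log\Big(N\sum_uq(u)\,\E2^{Z_u}\Big).\qedhere
\]
\end{proof}

We come to the main lemma.

\begin{lemma}\label{Lmain}
Let $N$ be large, $\dim X\le N$, and let $(\F_j)_{j=0}^N$ be a filtration on a finite probability space. Let $\mu_j,\rho_j$ be martingales whose values are real functions on $X$, with $|\mu_j|\le\rho_j$ and $\rho_j(X)\le1$. Then
\[
\PP\Big(\max_{a\in X^*}\sum_{j<N}|\widehat\mu_{j+1}(a)-\widehat\mu_j(a)|>\frac N{(\log N)^{1/4}}\Big)\le\frac1N .
\]
\end{lemma}

\begin{proof}
Put $\Lambda=\log N$ and $\eps=\Lambda^{-3/5}$. Suppose that the event $E$ in question has probability greater than $1/N$. At each point of $E$ let $a$ be a maximizing functional. Put $\Q=\PP(\cdot\mid E)$; entropies of random variables on $E$ are taken under $\Q$. Then
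\begin{equation}\label{contra}
\mathcal V:=\frac1N\EQ\sum_{j<N}|\widehat\mu_{j+1}(a)-\widehat\mu_j(a)|>\Lambda^{-1/4}.
\end{equation}

A \emph{sieve} consists of a random variable $U$ on $E$ and, for each of its values $u$, random sets $Y_0^u,\dots,Y_N^u\subset X$. These are defined on the whole probability space, and $Y_j^u$ is $\F_j$-measurable. On $E$ we write $Y_j=Y_j^U$, and we drop superscripts from other objects in the same way. The sieve has \emph{complexity} at most $\ell$ if
\[
H(U)\le\ell,\qquad\EQ\#\{j:Y_{j+1}\ne Y_j\}\le\ell .
\]
Its \emph{mass} and \emph{error} are
\[
m=\frac1N\sum_{j<N}\EQ\,\rho_j(Y_j),\qquad e=\max_j\max_E\big|\widehat\mu_j(a)-\widehat{\mu_j\one_{Y_j}}(a)\big| .
\]

\emph{Claim.} Let a sieve have complexity at most $\ell$, where $\Lambda\le\ell\le N^{c_1/2}$. Then there is a sieve of complexity at most $\ell\Lambda^{10}$, error at most $e+2\Lambda^{-2}$ and mass $m'\le m$, such that
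\begin{equation}\label{claim}
\mathcal V\lesssim e+\sqrt\eps+(m-m')/\eps .
\end{equation}

The claim proves the lemma. Start from $Y_j=X$, $\ell=\Lambda$, and apply it $K$ times, where $K$ is a small constant times $\Lambda/\log\Lambda$. All errors are $O(1/\Lambda)$, and at some step $m-m'\le1/K$. Then \eqref{claim} gives $\mathcal V\lesssim\Lambda^{-3/10}$, which contradicts \eqref{contra} for large $N$.

To prove the claim, put
\[
b=\lfloor N/(\ell\Lambda^2)\rfloor,\qquad s=b/\Lambda^2,\qquad\eta=s/\Lambda^2 .
\]
Then $\eta\ge\Lambda\eta_0$ and $N/\eta\le2\ell\Lambda^6$.

\smallskip
\emph{Step 1. The new sieve.} Fix once and for all an output of Lemma \ref{L4} for each input. An \emph{instruction} is a pair of integers $(j,i)$ with $0\le j\le N$ and $1\le i\le N^2$. Given $u$ and a sequence of at most $N/\eta$ instructions, run the following procedure at every point of the probability space. Start with $G=\emptyset$ and $T=\{0\}$. At time $j=0,\dots,N$, apply Lemma \ref{L4} to $T$, $\eta$ and the restrictions of $\mu_j,\rho_j$ to $Y_j^u\setminus G$.
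\begin{itemize}
\item[(a)] If $\rho_j(G^+)\ge\Lambda^{-2}$, replace $G$ by $G\cup G^+$ and repeat time $j$.
\item[(b)] Otherwise, if the first unused instruction is $(j,i)$ and the list has an $i$-th pair $(S,\Gamma)$, use this instruction, replace $T$ by $T+S$ and repeat time $j$.
\item[(c)] Otherwise record $G_j=G$, $T_j=T$ and pass to time $j+1$.
\end{itemize}
For fixed input, $G_j$ and $T_j$ are $\F_j$-measurable and increase with $j$. Case (a) occurs at most $\Lambda^2$ times for each $j$. So $G_j$ is covered by $(N+1)\Lambda^22^{\eta+\eta_0}\le2^{2\eta}$ cosets of $T_j$.

At a point of $E$ we take $u=U$ and write the instructions during the run. Whenever (a) does not apply and $a|_S\in\Gamma$ for some listed pair, we add an instruction naming that pair. Each instruction raises $\dim T$ by more than $\eta$, so there are at most $N/\eta$ of them. Let $U'$ consist of $U$ and this sequence, and put $Y_j'=Y_j\cap G_j$. Then
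\[
H(U')\le\ell+O(\Lambda N/\eta)\lesssim\ell\Lambda^7 .
\]
By Lemma \ref{L4}, the error of the new sieve is at most $e+\Lambda^{-2}+3/N$.

For a fixed value of $U'$ put $\zeta_j=\rho_j(G_j\setminus G_{j-1})$. The martingale property gives
\[
\E\Big(\sum_{i>j}\zeta_i\Bigm|\F_j\Big)=\E\big(\rho_N(G_N\setminus G_j)\mid\F_j\big)\le1 .
\]
Hence $\EQ\sum\zeta_j\lesssim\ell\Lambda^7$ by Lemma \ref{L6}. Each change of $G_j$ contributes at least $\Lambda^{-2}$ to this sum. So the new sieve has complexity $O(\ell\Lambda^9)\le\ell\Lambda^{10}$. Also
\begin{equation}\label{loss}
N(m-m')=\sum_{j<N}\EQ\,\rho_j(Y_j\setminus G_j)\ge0 .
\end{equation}

\smallskip
\emph{Step 2. Subspaces on which $a$ has a short description.} Choose a residue class modulo $b$ which contributes at most $N(m-m')/b$ to \eqref{loss}. Let $\mathcal J$ consist of the $j\ge0$ in this class with $j+b\le N$. We call the intervals $[j,j+b]$, $j\in\mathcal J$, \emph{blocks}.

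Let $j\in\mathcal J$, let $u$ be a value of $U$, and let $\Omega'$ be an atom of $\F_j$. On $\Omega'$ put
\[
B_j^u=\big\{y\in Y_j^u:\ \Q(y\in G_j\mid\Omega',\,U=u)\ge1-\eps\big\},
\]
with $B_j^u=\emptyset$ if the condition has probability zero. Then $\eps\,\EQ\rho_j(Y_j\setminus B_j)\le\EQ\rho_j(Y_j\setminus G_j)$. Therefore
\begin{equation}\label{uncov}
\sum_{j\in\mathcal J}\EQ\,\rho_j(Y_j\setminus B_j)\le\frac{N(m-m')}{\eps b}.
\end{equation}

Apply Lemma \ref{L5} successively for $j\in\mathcal J$, starting from the zero subspace and using the same conditional laws of $(T_j,G_j)$. We obtain increasing $\F_j$-measurable subspaces $R_j^u$ such that $B_j^u$ is covered by $2^s$ cosets of $R_j^u$. Writing $R_{j-b}=\{0\}$ for the first $j$, we have
\begin{equation}\label{bits}
\EQ\sum_{j\in\mathcal J}\big[\dim(R_j+T_j)-\dim(R_{j-b}+T_j)\big]\le3\eps N .
\end{equation}
Note that $B_j^u$ and $R_j^u$ depend on $u$, but not on the instructions.

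Let $U''$ consist of $U'$ and two binary strings. The first gives, for each instruction, the position of $a|_S$ in $\Gamma$. Together with $U'$ and $\F_j$, it determines $a$ on $T_j$. The second gives, successively for $j\in\mathcal J$, the values of $a$ on a basis of $R_j+T_j$ modulo $R_{j-b}+T_j$, chosen by a fixed rule. Its length is at most $N$, and its mean length is bounded by \eqref{bits}. Thus
\begin{equation}\label{HU}
H(U'')\le H(U')+\frac N\eta(\eta_0+1)+3\eps N+O(\Lambda)\lesssim\eps N .
\end{equation}
Reading the strings in order, we obtain for each value $u''$ of $U''$ an $\F_j$-measurable functional $a_j^{u''}\in X^*$. We take it to be zero where the strings cannot be decoded. On $E$, the functional $a_j=a_j^{U''}$ agrees with $a$ on $R_j$.

\smallskip
\emph{Step 3. Proof of \eqref{claim}.} Fewer than $2b$ increments lie outside the blocks. The mean number of blocks in which $Y_i$ changes is at most $\ell$. Both kinds contribute $O(b\ell/N)=O(\Lambda^{-2})$ to $\mathcal V$. In any other block $[j,j+b]$,
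\begin{equation}\label{split}
\widehat\mu_i(a)=\widehat{\mu_i\one_{B_j}}(a)+\widehat{\mu_i\one_{Y_j\setminus B_j}}(a)+O(e).
\end{equation}

Consider the second term. For fixed $u$ let $\theta_j=\rho_j(Y_j^u\setminus B_j^u)$, and let $\bar\theta_j$ be the average of $\rho_i(Y_j^u\setminus B_j^u)$ over $j\le i\le j+b$. Since $0\le\bar\theta_j\le1$,
\[
\E(2^{\bar\theta_j}\mid\F_j)\le1+\theta_j\le2^{2\theta_j}.
\]
So Lemma \ref{L6}(ii) gives $\EQ\sum\bar\theta_j\le2\EQ\sum\theta_j+2\ell$. The variation of the second term over a block is at most $4b\bar\theta_j$. By \eqref{uncov}, its contribution to $\mathcal V$ is $O((m-m')/\eps+\Lambda^{-2})$.

Consider the first term. Divide $B_j$ into at most $2^s$ cells $C$ by the cosets of $R_j$. For $i$ in the block put
\[
p_i(C)=\rho_i(C),\qquad\xi_i(C)=\widehat{\mu_i\one_C}(a_j),\qquad z_i=\xi_i/p_i\in[-1,1],
\]
where $0/0=0$. The functional $a-a_j$ is constant on each cell, and
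\[
\xi_{i+1}-\xi_i=z_i(p_{i+1}-p_i)+p_{i+1}(z_{i+1}-z_i).
\]
Hence the increment of the first term is at most
\begin{equation}\label{incr}
\|p_{i+1}-p_i\|_1+\zeta_{i+1}^{1/2},\qquad\zeta_{i+1}=\sum_Cp_{i+1}(C)\big(z_{i+1}(C)-z_i(C)\big)^2 .
\end{equation}

For fixed $u$, the vector $p_i$, completed by one coordinate to a probability vector, is a martingale on the block. Its entropy is at most $s+1$. By \eqref{pinsker}, Lemma \ref{L6}(i) applies in each block to $\|p_{i+1}-p_i\|_1^2$, with $K=2(s+1)$. Multiplying over the blocks and using Lemma \ref{L6}(ii), we get
\[
\EQ\sum_i\|p_{i+1}-p_i\|_1^2\lesssim s\,(N/b+H(U)+\Lambda)\lesssim N\Lambda^{-2}.
\]

For fixed $u''$, both $p_i$ and $\xi_i$ are martingales on the block. Therefore
\[
\E(\zeta_{i+1}\mid\F_i)=\E(\Psi_{i+1}\mid\F_i)-\Psi_i,\qquad\Psi_i=\sum_Cp_i(C)z_i(C)^2\in[0,1].
\]
So Lemma \ref{L6}(i) applies in each block with $K=4$. By Lemma \ref{L6}(ii) and \eqref{HU},
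\[
\EQ\sum_i\zeta_i\lesssim N/b+H(U'')+\Lambda\lesssim\eps N .
\]
By \eqref{incr} and the Cauchy--Schwarz inequality, the first term of \eqref{split} contributes $O(\sqrt\eps)$ to $\mathcal V$. This proves \eqref{claim}.
\end{proof}

We return to the Walsh system. Let $\D_j$ be generated by the dyadic intervals of rank $j$, that is, of length $2^{-j}$. We regard $\{0,\dots,2^d-1\}$ as a vector space under digitwise addition $\oplus$. Let $f$ be real and $\D_d$-measurable, with $|f|\le2^A$ and $\|f\|_1\le1/2$. Put
\[
\tau=\min\{j:\E(|f|\mid\D_j)>1/2\},\qquad\F_j=\D_{j\wedge\tau},\qquad M_j^n=\E(fw_n\mid\F_j)
\]
for $0\le j\le d$ and $n<2^d$. We agree that $\min\emptyset=\infty$ and $\F_\infty=\F_d$. Then
\[
|M_j^n|\le\E(|f|\mid\F_j)\le1,\qquad|\{\tau<\infty\}|\le2\|f\|_1 .
\]

A \emph{tile} of rank $j$ is a pair $(I,m)$, where $I$ is a dyadic interval of rank $j$ on which $\tau>j$, and $m<2^d$ is a multiple of $2^j$. It is \emph{$\theta$-large} if $|M_j^m|>\theta$ on $I$. For such an interval $I$ and $n\oplus m<2^j$, the function $w_{n\oplus m}$ is constant on $I$. Hence
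\begin{equation}\label{sign}
M_i^n=w_{n\oplus m}M_i^m\quad\text{on }I,\qquad i\ge j .
\end{equation}
A sequence $(M_i)$ \emph{has $k$ jumps of size $\delta$} if there are $i_0<\dots<i_k$ with $|M_{i_h}-M_{i_{h-1}}|>\delta$ for $1\le h\le k$.

The first step in the next proof is a martingale form of Chang's lemma \cite{Ch}.

\begin{lemma}\label{L8}
Let $A$ be large, $1/A\le\delta\le1$, and
\[
N=\lceil A\delta^{-4}\rceil,\qquad J=\lceil3\delta^{-1}N(\log N)^{-1/4}\rceil .
\]
For all $x$ outside a set of measure $O(\|f\|_1)$ the following holds. If $(I,m)$ is a $\delta$-large tile of rank $j$ and $x\in I$, then $(M_i^m(x))_{i\ge j}$ has at most $J$ jumps of size $\delta$.
\end{lemma}

\begin{proof}
\emph{Step 1. The span of the large frequencies.} Put $P_j=\{0,\dots,2^j-1\}$. Start with $W=\{0\}$ and follow the intervals containing $x$. At rank $j$, as long as the current interval carries a $\delta$-large tile with $m\notin W+P_j$, add the least such $m$ to $W$. Call the result $W_j$. Let $m_1,\dots,m_\nu$ be the added frequencies and $\sigma_1\le\dots\le\sigma_\nu$ the corresponding ranks. We show that
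\begin{equation}\label{chang}
\int\nu\le6A\delta^{-2}\|f\|_1 .
\end{equation}

Put $\epsilon_i=w_{m_i}\operatorname{sgn}M_{\sigma_i}^{m_i}$ for $i\le\nu$, and $\epsilon_i=0$, $\sigma_i=\infty$ for $i>\nu$. Let $\Sigma=\sum\epsilon_i$. Then
\[
\int f\Sigma\ge\delta\int\nu,\qquad\int|f|\nu=\sum_i\int_{\{\nu\ge i\}}\E(|f|\mid\F_{\sigma_i})\le\int\nu .
\]
On an atom of $\F_{\sigma_i}$ with $i\le\nu$, the function $w_{m_i}$ is orthogonal to all products of $w_{m_1},\dots,w_{m_{i-1}}$, including the empty product. Thus $\epsilon_i$ has mean zero given $\F_{\sigma_i}$ and $\epsilon_1,\dots,\epsilon_{i-1}$, and these $\sigma$-algebras increase with $i$.

Put $Z=\delta|\Sigma|-\delta^2\nu/2$. The inequality $\cosh\delta\le e^{\delta^2/2}$ and Doob's inequality give
\[
\int_{\{\nu\ge1\}}e^Z\le2|\{\nu\ge1\}|\le2\|f\|_1/\delta .
\]
Since $|f|Z\le2A|f|+2^Ae^{Z-2A}$, and $Z=0$ when $\nu=0$, we get $\int|f|Z\le3A\|f\|_1$. Consequently
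\[
\delta^2\int\nu\le\delta\int|f||\Sigma|\le3A\|f\|_1+\frac{\delta^2}2\int\nu ,
\]
which is \eqref{chang}.

\smallskip
\emph{Step 2. A change of time.} For a subspace $W$ define $\pi_W:\II\to W^*$ by $w_m=(-1)^{m\cdot\pi_W}$, $m\in W$. Let $q_j^W$ be the probability vector with coordinates
\[
\E\big(f^{\pm}\one_{\{\pi_W=y\}}\mid\F_j\big),\quad y\in W^*,\qquad\text{and}\qquad1-\E(|f|\mid\F_j).
\]
For $m\in W$ we have $|M_i^m-M_j^m|\le\|q_i^W-q_j^W\|_1$.

Let $t_0$ be the first rank at which $x$ lies in the interval of a $\delta$-large tile. By Doob's inequality, $|\{t_0<\infty\}|\le\|f\|_1/\delta$. Given $t_k<\infty$ and $W=W_{t_k}$, let $t_{k+1}$ be the first $j>t_k$ with
\[
W_j\ne W\quad\text{or}\quad\|q_j^W-q_{t_k}^W\|_1>\delta/3 .
\]
If $t_k=\infty$, put $t_{k+1}=\infty$. Let $\mathcal K$ be the number of finite $t_k$.

We have $H(q_j^W)\le2+\dim W$, and adding one dimension to $W$ raises $H(q_j^W)$ by at most $1$. Summing \eqref{pinsker} over $k$ therefore gives
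\[
\sum_k\int_{\{t_k<\infty\}}\big\|q_{t_{k+1}}^{W_{t_k}}-q_{t_k}^{W_{t_k}}\big\|_1^2\le2\int\nu+4|\{t_0<\infty\}| .
\]
Together with \eqref{chang} this yields $\int\mathcal K\lesssim N\|f\|_1$. We discard the set where $\mathcal K>N$ or $\nu>N$. Its measure is $O(\|f\|_1)$.

\smallskip
\emph{Step 3. Counting jumps.} Let $I'$ be an atom of $\F_{t_k}$ on which $t_k<\infty$ and $W=W_{t_k}$ has dimension at most $N$. Apply Lemma \ref{Lmain} on $I'$, with $X=W^*$, the filtration $(\F_{t_{k+i}})_{i=0}^N$, and
\[
\mu_i(y)=\E(f\one_{\{\pi_W=y\}}\mid\F_{t_{k+i}}),\qquad\rho_i(y)=\E(|f|\one_{\{\pi_W=y\}}\mid\F_{t_{k+i}}).
\]
Outside a subset of measure $|I'|/N$ we obtain
\begin{equation}\label{var}
\sum_{i<N}\big|M_{t_{k+i+1}}^{m'}-M_{t_{k+i}}^{m'}\big|\le N(\log N)^{-1/4}\qquad\text{for all }m'\in W .
\end{equation}
We discard all these subsets. Their total measure is at most $N^{-1}\int\mathcal K\lesssim\|f\|_1$.

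Let $x$ and $(I,m)$ be as in the lemma, with $t_k\le j<t_{k+1}$. There is $m'\in W_j=W_{t_k}$ with $m\oplus m'<2^j$. By \eqref{sign}, the sequences for $m$ and $m'$ have the same jumps from rank $j$ on. For $h\ge k$ and $t_h\le i<t_{h+1}$ we have $|M_i^{m'}-M_{t_h}^{m'}|\le\delta/3$. So each jump of size $\delta$ accounts for at least $\delta/3$ of the sum in \eqref{var}, and different jumps use different terms.
\end{proof}

\section{Proof of Theorems}

\begin{proof}[Proof of Theorem \ref{T1}]
The deduction from Lemma \ref{L8} follows the classical scheme of \cite{Ca,Bi,Sj}. We may assume that $A$ is large, that $f$ is real, and that $\|f\|_1\le1/2$. For $n<2^d$ we have $S_nf=S_n\E(f\mid\D_d)$. So we may also assume that $f$ is $\D_d$-measurable and $n<2^d$, provided the bounds do not depend on $d$.

Grouping the indices $k<n$ by the leading digit of $k\oplus n$ gives
\begin{equation}\label{paley}
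S_nf(x)=w_n(x)\sum_{j<d}n_j\big(M_{j+1}^n(x)-M_j^n(x)\big)\qquad\text{if }\tau(x)=\infty .
\end{equation}
Choose $\delta=2^{-s_0}$ within a factor $2$ of $(\log A)^{-1/24}$. In Lemma \ref{L8} we then have
\[
J\lesssim A\delta^{-5}(\log A)^{-1/4}\lesssim\delta A .
\]
We discard the exceptional set of that lemma and the set $\{\tau<\infty\}$.

Say that a tile $(I',m')$ \emph{precedes} a tile $(I,m)$ of rank $j$ if $I'\supset I$ and $m'\oplus m<2^j$. This is a partial order. For incomparable tiles the functions $\one_Iw_m$ are orthogonal. For $s\ge s_0$ let $\mathcal T_s$ be the set of $2^{-s}$-large tiles that are preceded by no other such tile. By Bessel's inequality,
\begin{equation}\label{bessel}
\sum_{(I,m)\in\mathcal T_s}|I|\le4^s\|f\|_2^2\le4^s2^A\|f\|_1 .
\end{equation}

Fix $(I,m)\in\mathcal T_s$ and put $\theta=2^{-s}$. On $I$ let $\sigma_0$ be the rank of $I$, and define
\begin{gather*}
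\sigma_{i+1}=\min\{k>\sigma_i:\ |M_k^m-M_{\sigma_i}^m|>4\theta\},\\
Z_i=\max_{\sigma_i\le k<\sigma_{i+1}}\Big|\sum_{\sigma_i\le j<k}m_j(M_{j+1}^m-M_j^m)\Big| ,
\end{gather*}
with $Z_i=0$ if $\sigma_i=\infty$.

The modulus $|M_{j+1}^m-M_j^m|$ is $\F_j$-measurable. If it exceeds $8\theta$ for some $\sigma_i\le j<\sigma_{i+1}$, then $\sigma_{i+1}=j+1$. Deleting such an increment leaves, between $\sigma_i$ and $\sigma_{i+1}$, a martingale bounded by $12\theta$. Its transform by the digits $m_j$ has BMO norm $O(\theta)$. So the martingale John--Nirenberg inequality \cite{Gar} gives
\begin{equation}\label{JN}
\E\big(e^{cZ_i/\theta}\mid\F_{\sigma_i}\big)\le2
\end{equation}
with an absolute $c>0$.

By orthogonality of martingale differences, the mean number of finite $\sigma_i$ on $I$ is at most $1+4^s$. Hence
\begin{equation}\label{Zmax}
\max_iZ_i\le c^{-1}2^{-s}(A+4s)
\end{equation}
outside a subset of $I$ of measure $4^{s+1}e^{-A-4s}|I|$. For $s=s_0$, multiplying the inequalities \eqref{JN} also gives
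\begin{equation}\label{Zsum}
\sum_{i\le J}Z_i\le c^{-1}\delta(J+1+A+2s_0)
\end{equation}
outside a subset of measure $e^{-A-2s_0}|I|$. By \eqref{bessel}, all these subsets, over all $s$ and all tiles, have total measure $O(\|f\|_1)$. We discard them too.

Fix a remaining point $x$ and $n<2^d$, and write $M_j=M_j^n(x)$. For $s\ge s_0$ let $j_s$ be the first $j$ with $|M_j|>2^{-s}$. Thus $j_{s+1}\le j_s$, and $M_j=0$ before all the $j_s$. If $j_s<\infty$, then some $(I,m)\in\mathcal T_s$ has $x\in I$, rank at most $j_s$, and $m\oplus n<2^{j_s}$. By \eqref{sign}, for $j\ge j_s$ we have $n_j=m_j$ and $M_j=\pm M_j^m(x)$, with a fixed sign. We split the sum in \eqref{paley} into three parts.

First take the increments that end at one of the ranks $j_s$. Each is at most $2|M_{j_s}|$, and $|M_{j_s}|\le2^{1-s}$ when $j_s<j_{s-1}$. Their sum is $O(1)$.

Next let $s>s_0$, and take the increments with both ends in $[j_s,j_{s-1})$. On this range $|M_j|\le2\theta$, where $\theta=2^{-s}$. So the range contains at most one of the times $\sigma_i$ of the tile $(I,m)$. By \eqref{Zmax}, these increments contribute at most
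\[
3\max_iZ_i+4\theta\lesssim2^{-s}(A+s).
\]
The sum over $s>s_0$ is $O(\delta A)$.

Finally take the increments with $j\ge j_{s_0}$. By Lemma \ref{L8}, the corresponding tile in $\mathcal T_{s_0}$ has $\sigma_{J+1}=\infty$ at $x$. By \eqref{Zsum}, this part is at most
\[
2\sum_{i\le J}Z_i+2J\lesssim\delta A .
\]
Altogether $|S_nf(x)|\lesssim\delta A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $f_0=f\one_{\{|f|\le2\}}$. For $k\ge1$ let $f_k$ be the part of $f$ where $2^{2^{k-1}}<|f|\le2^{2^k}$, and put
\[
V_k=C2^{k+1}(k+1)^{-1/24},
\]
with $C$ from Theorem \ref{T1}. For $k\ge k_0$ and $\lambda\ge2^{-k}$, the function $V_kf_k/\lambda$ is bounded by $2^{2^{k+1}}$. So Theorem \ref{T1} gives
\begin{equation}\label{weak}
|\{S^*f_k>\lambda\}|\lesssim V_k\|f_k\|_1/\lambda,\qquad\lambda\ge2^{-k}.
\end{equation}
Integrating over $k^{-2}\le\lambda\le1$, we get
\[
\int\min(S^*f_k,1)\lesssim k^{-2}+2^kk^{-1/24}\log k\,\|f_k\|_1 .
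\]
On the support of $f_k$, the quantities $\log|f|$ and $\log\log|f|$ are comparable to $2^k$ and $k$. Since $\gamma<1/24$, the right side is summable in $k$. Hence $\sum_{k\ge k_0}S^*f_k<\infty$ almost everywhere.

Each $f_k$ is bounded, so $S_nf_k\to f_k$ almost everywhere by \cite{Bi}. Also $S_nf=\sum_kS_nf_k$, because $\sum f_k$ converges to $f$ in $L_1$. Dominated convergence for series now gives $S_nf\to f$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
We keep the same decomposition and use the bound $\|S^*g\|_2\lesssim\|g\|_2$ of \cite{Sj}. It gives $\|S^*f_k\|_1\lesssim1$ for $k<k_0$. For $k\ge k_0$ we integrate \eqref{weak} over $2^{-k}\le\lambda\le2^{2^k}$ and use the $L_2$ bound for larger $\lambda$. This gives
\[
\|S^*f_k\|_1\lesssim2^{-k}+4^kk^{-1/24}\|f_k\|_1 .
\]
Summation over $k$ proves the first assertion.

Let $f$ be a function on $\II^2$. The sum $S_{n,2^k}f$ is the conditional expectation, with respect to $\D_k$ in the second variable, of $S_nf$ taken in the first. So Doob's inequality and the first assertion give
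\[
\Big|\Big\{\sup_{n,k}|S_{n,2^k}f|>\lambda\Big\}\Big|\lesssim\frac1\lambda\Big(1+\iint\psi(|f|)\Big).
\]
Given $t>0$, choose a Walsh polynomial $P$ with $\iint\psi(t|f-P|)\le1$. Apply the last inequality to $t(f-P)$. It follows that the set where $\limsup|S_{n,2^k}f-f|>2\lambda$ has measure $O(1/(t\lambda))$. Now let $t\to\infty$.
\end{proof}

\end{document}
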